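\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\cc}{{\bf C}}
\newcommand{\rr}{{\bf R}}
\newcommand{\zz}{{\bf Z}}
\newcommand{\pp}{{\bf P}}
\newcommand{\ov}{\overline}
\newcommand{\cL}{\mathcal}
\newcommand{\e}{\epsilon}
\newcommand{\RE}{\operatorname{Re}}
\newcommand{\IM}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Hulls and rigidity at a generic maximal complex tangent]
{Hulls and rigidity at a generic CR singularity of maximum complex tangent space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
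We consider a real $2p$-dimensional submanifold of $\cc^{2p}$ whose tangent space at one point is a complex subspace. For $p\geq10$ and an open dense set of quadratic parts, we prove that the local hull of holomorphy has interior points and that, in the real analytic case, every formal equivalence converges. The higher order terms are arbitrary, and neither deck transformations nor small divisors conditions are assumed. We also show that the hull is non-trivial for an open dense set of quadratic parts if and only if $p\geq3$. The proofs use the $K$-theory of real projective space to produce attached analytic discs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
Two local questions about a real $n$-dimensional submanifold $M$ of $\cc^n$ go back to Bishop~\cite{Bi65} and to Moser and Webster~\cite{MW83}. What is the hull of holomorphy of a small piece of $M$? If $M$ is real analytic, does its formal equivalence class determine its holomorphic one? Both questions concern the \emph{complex tangents} of $M$, the points where the tangent space contains a complex line.

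When the complex tangent space has dimension one, the models are the Bishop quadrics
$$
Q_\gamma\colon w=z\ov z+\gamma(z^2+\ov z^2),\quad 0\leq\gamma<\infty;\qquad Q_\infty\colon w=z^2+\ov z^2 .
$$
At an elliptic point ($\gamma<1/2$) the local hull is a Levi-flat manifold of dimension $n+1$; see \cite{Bi65,MW83,KW84,Hu98}. For elliptic surfaces the formal and holomorphic classifications agree \cite{MW83,Mo85,HY09}. At a hyperbolic point ($\gamma>1/2$) a surface is locally polynomially convex, by Forstneri\v c and Stout~\cite{FS91}, and the two classifications differ \cite{MW83,Go04}.

Gong and Stolovitch \cite{GS16,GS19} began the study of the other extreme, where $n=2p$ and the complex tangent space has dimension $p$. They assume that a branched covering associated with $M$ has $2^p$ deck transformations. For perturbations of products of elliptic quadrics satisfying a further commutativity condition, they show that the hull is a $3p$-dimensional union of polydiscs. They also prove that formal equivalence to a product quadric implies holomorphic equivalence under a Brjuno condition. For surfaces that condition is sharp, by Chen~\cite{Ch26}. As observed in \cite{GS16}, the deck transformations do not survive perturbation when $p>1$. We refer to \cite{GS26} for a recent survey.

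In this paper we treat the generic complex tangent of maximum dimension. We find that the division into elliptic and hyperbolic behavior is a low-dimensional phenomenon.

\subsection{Basic invariants and the main theorem}
In coordinates $(z,w)\in\cc^p\times\cc^p$, and after holomorphic quadratic terms are removed, the germs in question are
\begin{equation}\label{M}
M\colon w=F(z,\ov z)=E(z,\ov z)+O(|z|^3),\qquad E(z,\ov z)=h(z,\ov z)+q(\ov z,\ov z).
\end{equation}
Here $F$ is smooth, $h$ and $q$ are complex bilinear maps into $\cc^p$, and $q$ is symmetric. We call $E$ the \emph{quadratic part} of $M$. Let $\cL Q_p$ be the vector space of all such $E$, and let $Q_E$ be the quadric $w=E(z,\ov z)$. Set
$$
\delta_s(z,w)=(sz,s^2w).
$$
The hull of holomorphy $\cL H(X)$ of a set $X$ is the intersection of the pseudoconvex open sets containing $X$.

\begin{thm}\label{main}
Let $p\geq10$. There is an open dense subset $\cL V_p$ of $\cL Q_p$ such that the following hold for every $M$ with quadratic part in $\cL V_p$.
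\begin{itemize}
\item[(i)] For each neighborhood $U$ of the origin, $\cL H(M\cap U)$ has non-empty interior in $\cc^{2p}$.
\item[(ii)] If $M$ is real analytic, every formal biholomorphic map that sends $M$ onto a real analytic submanifold is convergent.
\end{itemize}
\end{thm}

Some genericity is necessary. A product of hyperbolic Bishop quadrics is polynomially convex for every $p$, and products of the surfaces in \cite{Go04} have divergent formal equivalences with such quadrics. The theorem says that both phenomena disappear after an arbitrarily small change of the quadratic part. The product quadrics of \cite{GS16} are holomorphically flat and hence are not in $\cL V_p$. Thus our results do not contain those of \cite{GS16}.

\subsection{Very free discs}
The set $\cL V_p$ is defined for every $p$ by the following condition.

\medskip\noindent
{\bf Condition V.} \emph{Some analytic disc with boundary in the totally real part of $Q_E$ is very free, i.e.\ its center can be moved in every direction of $\cc^{2p}$ by deformations through attached discs.}
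\medskip

See Definition~\ref{free} for the precise meaning. The name is borrowed from the theory of rational curves~\cite{Ko96}. Theorem~\ref{main} is the combination of the next three theorems.

\begin{thm}\label{dense}
The set $\cL V_p$ of quadratic parts satisfying condition {\rm V} is open, and it is dense if $p\geq10$. For every $p\geq2$, its closure contains the quadratic part of each product $Q_{\gamma_1}\times Q_{\gamma_2}\times Q''$, where $\gamma_1,\gamma_2<1/2$ and $Q''\subset\cc^{2p-4}$ is a quadric having a totally real point $($there is no factor $Q''$ if $p=2)$.
\end{thm}

To prove density, we show that for $p\geq10$ \emph{every} quadric has a complex tangent of a certain degenerate type away from the origin. We then find very free discs near that point. The first step is topological. The use of $K$-theory for real linear families of matrices is due to Adams, Lax and Phillips~\cite{ALP65}. For compact manifolds, relations between characteristic classes and the types of complex tangents were found by Webster~\cite{We85}. We do not know if $\cL V_p$ is dense for $3\leq p\leq9$.

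\subsection{Hull of holomorphy}
Condition V yields an open set similar to the wedges that Tumanov~\cite{Tu88} constructed for minimal CR manifolds.

\begin{thm}\label{hull}
Let $E\in\cL V_p$. There is an open ball $\Omega\subset\cc^{2p}$ such that, for every smooth $M$ with quadratic part $E$ and every neighborhood $U$ of the origin,
$$
\cL H(M\cap U)\supset\bigcup_{0<s<s_0}\delta_s(\Omega)\qquad\text{for some $s_0>0$}.
$$
\end{thm}

\subsection{Rigidity}
The same condition rules out divergence.

\begin{thm}\label{conv}
Let $M$ be real analytic with quadratic part $E\in\cL V_p$. Every formal biholomorphic map sending $M$ onto a real analytic germ $\widetilde M$ is convergent. Such a map is determined by its $k$-jet at the origin, where $k$ depends only on $E$.
\end{thm}

The proof parametrizes the map by a finite jet, in the spirit of Baouendi, Ebenfelt and Rothschild~\cite{BER97}, with discs in place of Segre varieties. Attached discs were used for convergence by Huang and Yin~\cite{HY09}, and for jet determination by Bertrand and Blanc-Centi~\cite{BB14}. Compare also Hwang's work \cite{Hw19} on the formal principle for rational curves.

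\subsection{The dimensions in which the hull is stably trivial}
For the mere existence of a hull we obtain the exact threshold.

\begin{thm}\label{thres}
{\rm(i)} Let $p\geq3$. For $E$ in an open dense subset of $\cL Q_p$, every smooth $M$ with quadratic part $E$ has elliptic complex tangents accumulating at the origin. In particular, each $\cL H(M\cap U)$ contains a manifold of dimension $2p+1$.

{\rm(ii)} Let $p=2$, and let $E$ be sufficiently close to the quadratic part of a given product of two hyperbolic Bishop quadrics. Then the origin has a polynomially convex compact neighborhood in every smooth $M$ with quadratic part $E$.
\end{thm}

Together with \cite{FS91}, this shows that a non-empty open set of quadratic parts forces a trivial hull exactly when $p=1$ or $p=2$. Related convexity results for one-dimensional hyperbolic complex tangents in $\cc^n$, $n>2$, are due to Alagandala~\cite{Al25} and to Slapar and Strle~\cite{SS26}.

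\subsection{Notation}
Smooth means $C^\infty$. The unit disc is $\Delta$, and $e_1,\dots,e_p$ is the standard basis of $\cc^p$. Put
$$
\Lambda(z)=\Lambda_E(z)=\frac{\partial E}{\partial\ov z}=h(z,\cdot)+2q(\ov z,\cdot).
$$
This $p\times p$ matrix is real linear in $z$. The manifold $M_s=\delta_s^{-1}M$ is the graph of $F_s(z,\ov z)=s^{-2}F(sz,s\ov z)$, which is smooth in $(s,z)$ with $F_0=E$. The polynomial hull of a compact set $K$ is $\widehat K$.

\section{Complex tangents and attached discs}\label{secdisc}

This section collects the standard facts on graphs and discs that we need.

\subsection{Complex tangents of a graph}\label{graph}
The complex tangent space of the graph $w=F(z,\ov z)$ consists of the vectors $(\ov v,F_z\ov v)$ with $F_{\ov z}v=0$. Suppose that $F_{\ov z}$ has rank $p-1$ at a point. Choose a non-zero vector $v$ and covector $\ell$ with $F_{\ov z}v=0$ and $\ell F_{\ov z}=0$, and put
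$$
A=\ell F_{z\ov z}(\ov v,v),\qquad A'=\ell F_{\ov z\ov z}(v,v).
$$
The Bishop invariant is $|A'|/(2|A|)$. Thus the point is elliptic if $|A'|<|A|$, and hyperbolic if $|A'|>|A|$.

The derivative of $\det F_{\ov z}$ in the direction $t\ov v$, $t\in\cc$, is a fixed non-zero multiple of $At+A'\ov t$. So near an elliptic or hyperbolic point, the complex tangents form a submanifold of codimension two, transverse in $M$ to the complex tangent line. Such a point persists, with its type, under $C^2$-small changes of $F$.

\subsection{Regular and very free discs}
Let $\cL B$ be the Sobolev algebra $H^1(\partial\Delta)$. Write $\cL B=\cL A\oplus\cL B_-$, where $\cL A$ consists of boundary values of holomorphic functions and $\cL B_-$ of functions with only negative Fourier modes. Let $P$ be the projection onto $\cL B_-$, and let $\av g$ be the mean of $g$ over $\partial\Delta$.

A disc $f=(z,w)$ attached to the graph of $F$ is the same as a solution $z\in\cL A^p$ of
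\begin{equation}\label{att}
PF(z,\ov z)=0.
\end{equation}
Its center is $f(0)=(z(0),\av{F(z,\ov z)})$. For a disc $f$ attached to $Q_E$, let $\cL K_f$ be the real vector space of $X\in\cL A^{2p}$ with $X(\zeta)\in T_{f(\zeta)}Q_E$ on $\partial\Delta$. Projection to the $z$-components identifies $\cL K_f$ with the kernel of the linearization of \eqref{att}.

\begin{defn}\label{free}
A disc $f$ attached to $Q_E$ is \emph{regular} if $\det\Lambda(z)\neq0$ on $\partial\Delta$ and the linearization $\cL A^p\to\cL B_-^p$ of \eqref{att} is onto. It is \emph{very free} if, in addition, $X\mapsto X(0)$ maps $\cL K_f$ onto $\cc^{2p}$.
\end{defn}

We recall the theory of partial indices; see Globevnik~\cite{Gl94} and Oh~\cite{Oh95}. If $f(\partial\Delta)$ lies in the totally real part of $Q_E$, then $f$ is smooth on $\ov\Delta$ by reflection, and
$$
T_{f(\zeta)}Q_E=\Theta(\zeta)\diag(\zeta^{\kappa_1/2},\dots,\zeta^{\kappa_{2p}/2})\,\rr^{2p},\qquad|\zeta|=1.
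$$
Here the $\kappa_j$ are integers, and the matrix $\Theta$ is holomorphic in $\Delta$ and smooth and invertible on $\ov\Delta$. The disc is regular if all $\kappa_j\geq-1$. Moreover $\cL K_f=\Theta\bigoplus_j\cL P_{\kappa_j}$, where $\cL P_\kappa$ is the space of polynomials $\sum_0^\kappa c_i\zeta^i$ with $c_i=\ov c_{\kappa-i}$. Its real dimension is $\max(\kappa+1,0)$.

\begin{lemma}\label{two}
If $f$ is very free, then $g(\zeta)=f(\zeta^3)$ is regular, and for distinct $\zeta_0,\zeta_1\in\Delta$ the map $X\mapsto(X(\zeta_0),X(\zeta_1))$ sends $\cL K_g$ onto $\cc^{2p}\times\cc^{2p}$.
\end{lemma}
\begin{proof}
Evaluation at $0$ maps each $\cL P_{\kappa_j}$ onto $\cc$, so $\kappa_j\geq1$. The indices of $g$ are $3\kappa_j\geq3$. For $\kappa\geq3$, the elements of $\cL P_\kappa$ vanishing at $\zeta_0$ and $\zeta_1$ form the subspace $\prod_i(\zeta-\zeta_i)(1-\ov\zeta_i\zeta)\cdot\cL P_{\kappa-4}$, which has codimension $4$.
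\end{proof}

\begin{lemma}\label{comp}
The set $\cL R$ of pairs $(E,f)$, with $f$ a regular disc of $Q_E$, is a real analytic manifold. In each of its connected components the very free pairs are either dense or absent. The set $\cL V_p$ is open.
\end{lemma}
\begin{proof}
The map $(E,z)\mapsto PE(z,\ov z)$ is polynomial. At a regular pair its derivative in $z$ is onto with finite-dimensional kernel. By the implicit function theorem, $\cL R$ is a real analytic manifold, $\cL R\to\cL Q_p$ is a submersion, and the $\cL K_f$ form a real analytic vector bundle on each component. A pair fails to be very free exactly when the real analytic bundle map $X\mapsto X(0)$ has rank less than $4p$. The assertions follow.
\end{proof}

\section{Degenerate complex tangents of quadrics}\label{sectop}

In this section we show that topology forces every quadric of high enough dimension to have special complex tangents.

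\begin{defn}
A point $\xi\in\cc^p\setminus\{0\}$ is \emph{degenerate of order $r$} for $E$ if there are subspaces $L\subset V\subset\cc^p$ and $W\subset(\cc^p)^*$, of dimensions $1,r,r$, such that
\begin{equation}\label{deg}
\Lambda(\xi)V=0,\qquad W\Lambda(\xi)=0,\qquad Wq(L,V)=0.
\end{equation}
\end{defn}

\begin{prop}\label{force}
Every $E\in\cL Q_p$ has a degenerate point of order $1$ if $p\geq3$, and a degenerate point of order $2$ if $p\geq10$.
\end{prop}

\subsection{An obstruction in $K$-theory}
Let $X$ be a product of flag manifolds, and let $\chi\colon K(X)\to\zz$ be the holomorphic Euler characteristic. For a vector bundle $G$ put $\lambda_t(G)=\sum_j t^j\bigwedge^jG$.

\begin{lemma}\label{BU}
Let $G_+,G_-$ be complex vector bundles on $X$. Let $\sigma_\pm(\xi,\cdot)$ be sections of $G_\pm^*$ that depend continuously on $\xi\in S^{2p-1}$ and satisfy $\sigma_\pm(-\xi,\cdot)=\pm\sigma_\pm(\xi,\cdot)$. If they have no common zero, then for every $T\in K(X)$ the integer
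$$
N=\chi\bigl(T\,\lambda_{-1}(G_+)\,\lambda_1(G_-)\bigr)
$$
is divisible by $2^p$.
\end{lemma}
\begin{proof}
Let $H$ be the complexified Hopf line bundle on $\rr\pp^{2p-1}$. Then $H^2=1$, and $H-1$ has additive order $2^{p-1}$ in $K(\rr\pp^{2p-1})$ \cite[Theorem 7.3]{Ad62}. The pair $(\sigma_+,\sigma_-)$ is a nowhere vanishing section of the dual of $G_+\oplus(H\otimes G_-)$ over $\rr\pp^{2p-1}\times X$. Its Koszul complex is exact, so
$$
\lambda_{-1}(G_+)\Bigl({\textstyle\bigwedge^{\rm even}}G_--H\,{\textstyle\bigwedge^{\rm odd}}G_-\Bigr)=0
$$
in $K(\rr\pp^{2p-1}\times X)=K(\rr\pp^{2p-1})\otimes K(X)$. Multiply by $T$ and apply $1\otimes\chi$. We get $N_0-N_1H=0$ for integers with $N_0+N_1=N$. Hence $N_0=N_1$, and $2^{p-1}$ divides $N_1$.
\end{proof}

We let $X$ be the product of the manifold of flags $L\subset V$ and the manifold of flags $L'\subset W$, where $L'$ is an auxiliary line. We use the same letters for the tautological bundles. Put $U=\cc^p/V\cong V^\perp$ and
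$$
G_-=V^{\oplus p}\oplus(W\otimes U),\qquad G_+=W\otimes L\otimes V.
$$
The section $\sigma_-$ consists of $\Lambda(\xi)|_V$ and of the form $(\ell,u)\mapsto\ell\Lambda(\xi)u$ on $W\times V^\perp$. It is odd in $\xi$. The section $\sigma_+$ is $(\ell,v,u)\mapsto\ell q(v,u)$, which does not depend on $\xi$. Their common zeros are the solutions of \eqref{deg} with $|\xi|=1$. It remains to compute $N$ for a suitable $T$.

\subsection{Proof of Proposition~\ref{force}}
Put $\theta=(-1)^{p-1}$. Let $x$ be the tautological line bundle on $\pp^{p-1}$, and let $\chi_k=\chi(x^{-k})=\binom{k+p-1}{p-1}$, a polynomial in $k$. It vanishes for $-p<k<0$, and $\chi_{-p-k}=\theta\chi_k$.

For a Laurent polynomial $g$ set $[g]=\chi(g(x)(1+x)^p)$, and let $a_k=[x^{-k}]$. For $k>0$, $a_k$ is the coefficient of $t^k$ in $(1+t)^p(1-t)^{-p}$. We have
\begin{equation}\label{ak}
a_{-k}=\theta a_k,\quad a_0=1+\theta,\quad a_1=2p,\quad a_2=2p^2,\quad a_3=\tfrac13(4p^3+2p).
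\end{equation}
On the projective space of $(\cc^p)^*$, with tautological bundle $y$, we regard the classes of the first factor of $X$ as coefficients and set
$$
b_k=\chi\bigl(y^{-k}\lambda_y(U)\bigr)=\sum_j\chi_{k-j}{\textstyle\bigwedge^j}U.
$$

\emph{Order $1$.} Here $L=V=x$, $W=y$, and $U$ has rank $p-1$. So $b_0=1$ and $b_{-1}=\theta\det U=\theta x^{-1}$. Take $T=1$. Since $\lambda_{-1}(G_+)=1-x^2y$,
$$
N=[b_0-x^2b_{-1}]=[1-\theta x]=1+\theta-2p.
$$
For $p\geq3$ we have $0<|N|<2^p$, and Lemma~\ref{BU} gives a common zero.

\emph{Order $2$.} Put $x_1=L$ and $x_2=V/L$. On the manifold $\Fl$ of flags $L\subset V$,
\begin{equation}\label{JT}
\chi(x_1^{-i}x_2^{-j})=\chi_i\chi_j-\chi_{i+1}\chi_{j-1},\qquad i,j\in\zz.
\end{equation}
For $i\geq j\geq1$ this is the Borel--Weil theorem combined with the Jacobi--Trudi formula. It holds in general because both sides are polynomials in $i,j$. The same formula applies to $y_1=L'$ and $y_2=W/L'$.

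We first integrate over the second factor of $X$. A star will denote the dual, i.e.\ the substitution $x_i\mapsto x_i^{-1}$. Now $U=p-V$ has rank $p-2$, so
$$
b_1=2p-V,\quad b_0=1,\quad b_{-1}=0,\quad b_{-2}=\frac{\theta}{x_1x_2},\quad b_{-3}=\frac{\theta(2p-V^*)}{x_1x_2}.
$$
We have $\lambda_{-1}(G_+)\lambda_1(W\otimes U)=g(y_1)g(y_2)$ with
$$
g(y)=(1-x_1Vy+x_1^3x_2y^2)\lambda_y(U).
$$
The classes $c_k=\chi(y^{-k}g(y))=b_k-x_1Vb_{k-1}+x_1^3x_2b_{k-2}$ satisfy
$$
c_1=2p-(x_1+x_2)(1+x_1),\qquad c_0=1+\theta x_1^2,\qquad c_{-1}=\theta x_1^2c_1^*.
$$
By \eqref{JT}, the integral over the second factor is
$$
c_0^2-c_1c_{-1}=\theta x_1^2\bigl(R_0(x_1)+R(x_1)x_2+R^*(x_1)x_2^{-1}\bigr),
$$
where
\begin{align*}
R_0(x)&=(2p+\theta)(x^2+x^{-2})+(2p-2)(x+x^{-1})-4p^2-2,\\
R(x)&=2px+2p-1-2x^{-1}-x^{-2}.
\end{align*}
Take $T=\theta x_1^{-2}x_2^{-1}$. The remaining factor of $\lambda_1(G_-)$ is $(1+x_1)^p(1+x_2)^p$. Applying \eqref{JT} again, we obtain
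$$
N=a_1[R_0]+a_0[R]+a_2[R^*]-a_0[x^{-1}R_0]-\theta a_1[x^{-1}R]-a_1[x^{-1}R^*].
$$

The brackets are read off from \eqref{ak}. If $p$ is even, then $a_0=0$ and
\begin{gather*}
[R_0]=0,\qquad [R^*]=6p^2+4p,\\
[x^{-1}R]=-\tfrac43p(p^2+2),\qquad[x^{-1}R^*]=4p^2(p+1).
\end{gather*}
If $p$ is odd, then with $D=p^2-1$,
\begin{gather*}
[R_0]=4(2p+1)D,\qquad [R]=[R^*]=2D,\qquad [x^{-1}R_0]=\tfrac43(2p^2-2p+3)D,\\
[x^{-1}R]=-\tfrac43pD,\qquad[x^{-1}R^*]=4(p+1)D.
\end{gather*}
Therefore
$$
N=\begin{cases}\frac43\,p^2(p^2-4),&p\text{ even},\\[2pt]
\frac43\,(p^2-1)(p+1)(7p-3),&p\text{ odd}.\end{cases}
$$
For $p\geq21$ we have $0<N<2^p$. For $p=10,11,\dots,20$, the exponent of $2$ in $N$ is
$$
9,\ 8,\ 8,\ 9,\ 10,\ 12,\ 12,\ 10,\ 10,\ 8,\ 8,
$$
respectively. Thus $2^p$ does not divide $N$ when $p\geq10$, and Lemma~\ref{BU} completes the proof.\qed

\subsection{A normal position}
Let $p>r$. Denote by $\cL Z_r$ the complex linear subspace of $\cL Q_p$ on which \eqref{deg} holds with
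$$
\xi=e_p,\quad V=\operatorname{span}(e_1,\dots,e_r),\quad L=\cc(e_1+\dots+e_r),\quad W=\operatorname{span}(e_1^*,\dots,e_r^*).
$$

\begin{cor}\label{normal}
Let $r=1$ and $p\geq3$, or let $r=2$ and $p\geq10$. The quadratic parts that can be brought into $\cL Z_r$ by linear changes of $z$ and of $w$ are dense in $\cL Q_p$.
\end{cor}
\begin{proof}
Given $E$, take $\xi,L,V,W$ as in \eqref{deg}. Choose $\xi_k\to\xi$ with $\ov\xi_k\notin V$, and put
$$
E_k(z,\ov z)=E(z,\ov z)+\frac{z\cdot\ov\xi_k}{|\xi_k|^2}\bigl(\Lambda_E(\xi)-\Lambda_E(\xi_k)\bigr)\ov z .
$$
Then $E_k\to E$, the form $q$ is unchanged, and $\Lambda_{E_k}(\xi_k)=\Lambda_E(\xi)$. So \eqref{deg} holds for $E_k$ at $\xi_k$. A substitution $z=A\tilde z$ replaces $\xi_k,L,V$ by $A^{-1}\xi_k,\ov A^{-1}L,\ov A^{-1}V$. Since $\ov\xi_k\notin V$, these can be put in the stated position. A linear change of $w$ then normalizes $W$.
\end{proof}

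\section{Existence of very free discs}\label{secfree}

We now prove Theorem~\ref{dense}. We attach small discs near a degenerate point of order $2$ and show that they all lie in one component of $\cL R$. By Lemma~\ref{comp}, it is then enough to test a single quadric.

\subsection{Small discs at a degenerate point}
Let $p\geq3$ and $E\in\cL Z_2$. Write $z=(z',z'')\in\cc^2\times\cc^{p-2}$, and split $E,h,q$ in the same way. With $v=e_1+e_2$, the conditions \eqref{deg} become
$$
\Lambda(e_p)=\begin{pmatrix}0&0\\0&\Lambda''\end{pmatrix},\qquad q'(v,u)=0\quad\text{for }u\in\cc^2.
$$
Let $B$ be the $2\times2$ matrix of $u\mapsto h'(v,u)$ on $\cc^2$. Let $\cL Z^0\subset\cL Z_2$ be defined by $\det\Lambda''\det B\neq0$. This set contains the example \eqref{ex} below. Being the complement of a complex hypersurface, it is connected and dense in $\cL Z_2$.

We look for discs of the form
\begin{equation}\label{ans}
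z=e_p+(\e a,\e^2b),\qquad a\in\cL A^2,\quad b\in\cL A^{p-2},\quad\e\in\rr.
\end{equation}
The terms of $E(z,\ov z)$ that are constant or complex linear in $z-e_p$ are annihilated by $P$. After division by $\e^2$, equation \eqref{att} becomes
\begin{equation}\label{bish}
P\bigl\{(0,\Lambda''\ov b)+E(c,\ov c)\bigr\}=0,\qquad c=(a,\e b).
\end{equation}
Write $a=\alpha+\zeta^{p+1}\tilde a$ and $b=\beta+\zeta\tilde b$, where $\alpha$ is a polynomial of degree at most $p$ and $\beta$ is constant.

At $\e=0$ and $a=\alpha_0:=\zeta^pv$, the function $E'(c,\ov c)=h'(v,v)$ is constant. So the first two equations in \eqref{bish} hold. With $\beta=0$, the other equations determine $\tilde b$. At this solution the derivative of \eqref{bish} in $(\tilde a,\tilde b)$ is block triangular, with diagonal blocks
$$
\tilde a\mapsto B\,\ov{\zeta\tilde a},\qquad\tilde b\mapsto\Lambda''\,\ov{\zeta\tilde b}.
$$
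Here we used $q'(v,\cdot)=0$ on $\cc^2$. The blocks are isomorphisms onto $\cL B_-^2$ and $\cL B_-^{p-2}$. Hence \eqref{bish} has a locally unique solution, real analytic in $(E,\e,\alpha,\beta)$, on a set
\begin{equation}\label{dom}
E\in\cL Z^0,\qquad|\e|+|\alpha-\alpha_0|+|\beta|<\rho(E),
\end{equation}
where $\rho$ is positive and continuous.

The function $\e^{-2}\det\Lambda(z)$ extends to $\e=0$, and it equals $\zeta^{2p}\det B\det\Lambda''$ at the base solution. After shrinking $\rho$, all the discs \eqref{ans} with $\e>0$ are therefore regular. The part $\e>0$ of \eqref{dom} is connected. So these discs lie in a single component of $\cL R$, which we call $\cL R_0$.

\subsection{An example}
We first need a fact on moments of Blaschke products. For $a=(a_1,a_2)$ put $m_k=\av{a_2^k\ov a_1}$.

\begin{lemma}\label{mom}
Let $p\geq2$, and set
$$
a_1=r_1\frac{\zeta^p+\sum_{k=1}^{p-1}c_k\zeta^k}{1+\sum_{k=1}^{p-1}\ov c_k\zeta^{p-k}},\qquad
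a_2=r_2\,\zeta\Bigl(\frac{\zeta+t}{1+t\zeta}\Bigr)^{p-1}.
$$
There are arbitrarily small $t>0$ for which the map
$$
\rr^2\times\cc^{p-1}\ni(r,c)\mapsto\bigl(\av{|a_1|^2},\av{|a_2|^2},m_1,\dots,m_{p-1}\bigr)
$$
has invertible differential at $r=(1,1)$, $c=0$.
\end{lemma}
\begin{proof}
We have $|a_j|=r_j$ on $\partial\Delta$. So it suffices to consider the real Jacobian $J(t)$ of $c\mapsto(m_1,\dots,m_{p-1})$, which is real analytic on $(-1,1)$. The variation of $a_1$ at $c=0$ is $\sum_k(c_k\zeta^k-\ov c_k\zeta^{2p-k})$. As $t\to1$, $a_2$ tends to $\zeta$ boundedly and almost everywhere. Thus the variation of $m_k$ tends to $\ov c_k$, and $|J(t)|\to1$. Hence the zeros of $J$ are isolated.
\end{proof}

\begin{lemma}\label{exl}
The component $\cL R_0$ contains a very free pair.
\end{lemma}
\begin{proof}
Let $E$ have the components
\begin{equation}\label{ex}
\begin{gathered}
E_1=z_1\ov z_1+z_2\ov z_p,\qquad E_2=z_2\ov z_2+iz_2\ov z_p,\qquad E_3=z_p\ov z_3-z_2\ov z_1,\\
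E_j=z_p\ov z_j-z_2\ov z_{j-1},\quad4\leq j\leq p.
\end{gathered}
\end{equation}
Then $q=0$, and $\Lambda''$ and $B$ are identity matrices. So $E\in\cL Z^0$.

The point $z(0)=e_p+(\e\alpha(0),\e^2\beta)$ can be varied freely. We may therefore fix $\alpha(0)=0$ and $\beta=0$. We must find $\e>0$ and $\alpha$ at which $w(0)$ has real rank $2p$ as a function of the other coefficients of $\alpha$.

Write $b=(b_3,\dots,b_p)$, so that $\ov b_j\in\cL B_-$. The last $p-2$ equations in \eqref{bish} are
$$
P\{(1+\e^2b_p)\ov b_3\}=P(a_2\ov a_1),\qquad P\{(1+\e^2b_p)\ov b_j\}=\e P(a_2\ov b_{j-1}),\quad j\geq4.
$$
Since $P(a_2Pg)=P(a_2g)$, induction gives
$$
\ov b_j=\e^{j-3}\bigl(P(a_2^{j-2}\ov a_1)+O(\e)\bigr).
$$
Since $a_2(0)=0$, we also have $\av{a_2Pg}=\av{a_2g}$. Taking means in \eqref{ex}, we get
\begin{gather*}
\RE w_j(0)=\e^2\bigl(\av{|a_j|^2}+O(\e)\bigr),\qquad j=1,2,\\
w_j(0)=z_j(0)-\e^{j-1}\bigl(m_{j-2}+O(\e)\bigr),\qquad3\leq j\leq p,\\
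\IM w_2(0)+i\IM w_1(0)=\av{z_2\ov z_p}=\e^p\bigl(m_{p-1}+O(\e)\bigr).
\end{gather*}
All terms are real analytic in $(\e,\alpha)$. Subtract the constants $z_j(0)$ and divide by the displayed powers of $\e$. The result is a real analytic map whose value at $\e=0$ is $(\av{|a_1|^2},\av{|a_2|^2},m_1,\dots,m_{p-1})$.

At $\e=0$ the equations for $a$ are $P|a_1|^2=P|a_2|^2=0$. By local uniqueness, our family contains the discs of Lemma~\ref{mom} with $t$, $c$ and $r-(1,1)$ small. So the map has rank $2p$ at $\e=0$ for some $\alpha$ arbitrarily close to $\alpha_0$. The same holds for small $\e>0$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{dense}$]
Openness was shown in Lemma~\ref{comp}. Let $p\geq3$. By Lemmas \ref{comp} and~\ref{exl}, the projection of $\cL R_0$ to $\cL Q_p$ lies in $\ov{\cL V_p}$. In particular $\cL Z_2\subset\ov{\cL V_p}$. Condition V is invariant under linear changes of $z$ and of $w$. So Corollary~\ref{normal} gives density for $p\geq10$.

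Consider next $Q_{\gamma_1}\times Q_{\gamma_2}\times Q''$ with $p\geq3$. We may assume that $Q''$ is totally real over $e_p$. Let $\phi_\gamma$ be the conformal map of $\Delta$ onto the ellipse $|z|^2+\gamma(z^2+\ov z^2)<1$ with $\phi_\gamma(0)=0$ and $\phi_\gamma'(0)>0$. Along the disc $(\phi_\gamma,1)$, the tangent plane of $Q_\gamma$ is spanned by $(i\zeta\phi_\gamma',0)$ and $(\phi_\gamma,2)$. So its partial indices are $2$ and $0$. It follows that
$$
z=e_p+\e\bigl(\phi_{\gamma_1}(\zeta^p),\phi_{\gamma_2}(\zeta^p),0\bigr)
$$
is a regular disc of the product. It depends continuously on $\gamma_1,\gamma_2\in[0,1/2)$. For $\gamma_1=\gamma_2=0$ and small $\e>0$ it is one of the discs \eqref{ans}. Hence all these discs belong to $\cL R_0$.

If $p=2$, the same path, without $e_p$, leads to the disc $a=\zeta^2v$ of $Q_0\times Q_0$. Deform that quadric to
$$
w_1=|z_1|^2+\eta z_2\ov z_1,\qquad w_2=|z_2|^2+i\eta z_2\ov z_1,\qquad\eta\in\rr.
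$$
The nearby discs are parametrized by $(\eta,\alpha)$ as before. They satisfy $\RE w_j(0)=\av{|a_j|^2}+O(\eta)$ and $\IM w_2(0)+i\IM w_1(0)=\eta m_1$. By Lemma~\ref{mom} some of them are very free, and Lemma~\ref{comp} applies again.
\end{proof}

\section{Hull of holomorphy}\label{sechull}

We now pass from the quadric to $M$ by means of the dilations.

\begin{proof}[Proof of Theorem~$\ref{hull}$]
A disc $z_0$ of $Q_E$ with totally real boundary is very free exactly when the smooth map
$$
(s,z)\mapsto\bigl(PF_s(z,\ov z),\,z(0),\,\av{F_s(z,\ov z)}\bigr)\in\cL B_-^p\times\cc^{2p}
$$
is a submersion in $z$ at $(0,z_0)$. Hence there is a ball $\Omega$, depending only on $E$, such that each point of $\ov\Omega$ is the center of a very free disc of $Q_E$.

By the implicit function theorem and compactness, there is $s_0>0$ with the following property. For each $Z\in\ov\Omega$ there is a continuous path of discs $f_s$, $0\leq s\leq s_0$, with $f_s$ attached to $M_s$ and $f_s(0)=Z$, and these discs are uniformly bounded.

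If $s_0$ is small, the discs $\delta_s\circ f_s$ have their boundaries in $M\cap U$. They form a continuous path starting at the constant disc $0$. By the continuity principle, every pseudoconvex open set containing $M\cap U$ contains them all. In particular it contains their centers $\delta_s(Z)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{thres}$ {\rm(i)}]
Let $\cL E_p$ be the set of $E$ for which $Q_E$ has an elliptic point. It is open by subsection~\ref{graph}.

For $E\in\cL Z_1$, the first row and column of $\Lambda(e_p)$ vanish, and $E_1$ has no $\ov z_1^2$ term. The coefficient of $z_1\ov z_1$ in $E_1$ is unrestricted. So are the coefficients of $z_p\ov z_k$ in $E_j$ for $j,k\geq2$. Thus for $E$ in a dense subset of $\cL Z_1$, the matrix $\Lambda(e_p)$ has rank $p-1$ and $Q_E$ has an elliptic point over $e_p$, with Bishop invariant $0$. By Corollary~\ref{normal}, $\cL E_p$ is dense.

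Let $E\in\cL E_p$. Since $F_s\to E$ in $C^2$ on compact sets, $M_s$ has an elliptic point near that of $Q_E$ for all small $s$. Its image under $\delta_s$ is an elliptic point of $M$, and it tends to $0$ with $s$. Near an elliptic point, a manifold of dimension $2p+1$ is filled by attached discs that shrink continuously to points of $M$ \cite{Bi65,KW84}. These discs lie in the hull by the continuity principle.
\end{proof}

\section{Convergence of formal equivalences}\label{secconv}

In this section we prove Theorem~\ref{conv}. After rescaling, a formal map becomes a power series in $s$ with polynomial coefficients, so it acts on discs of fixed size. The discs through two points express the map in terms of its jets at those points. These jets satisfy a differential equation in $s$ with a regular singularity.

\subsection{Rescaling}
Let $\Phi$ be a formal equivalence from $M$ to $\widetilde M$. Compose $\Phi$ with a polynomial automorphism, and change $\widetilde M$ accordingly, so that $\Phi$ is tangent to the identity and its $w$-components have no terms quadratic in $z$ alone. Then
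$$
\Phi_s:=\delta_s^{-1}\Phi\delta_s=I+\sum_{k\geq1}s^k\Phi^{(k)},
$$
where $\Phi^{(k)}$ is a polynomial map of degree at most $k+2$. The germ $\widetilde M$ is a graph $w=\widetilde F(z,\ov z)$. Writing $\Phi_s=(\Phi_s',\Phi_s'')$, we have
\begin{equation}\label{map}
\Phi_s''(z,F_s)=\widetilde F_s\bigl(\Phi_s'(z,F_s),\ov{\Phi'_s(z,F_s)}\bigr).
\end{equation}
This is an identity of power series in the real variable $s$, with coefficients polynomial in $z,\ov z$. At $s=0$ it says that $\widetilde F_0=E$.

Let $\cL D(z,w)=(z,2w)$. The definition of $\Phi_s$ gives
\begin{equation}\label{euler}
s\,\partial_s\Phi_s(Z)=D\Phi_s(Z)\,\cL DZ-\cL D\,\Phi_s(Z).
\end{equation}

\subsection{Parametrization by jets}
By Lemma~\ref{two}, $Q_E$ has a regular disc $f_0=(z_0,w_0)$ for which evaluation at two points $\zeta_0,\zeta_1\in\Delta$ maps $\cL K=\cL K_{f_0}$ onto $\cc^{2p}\times\cc^{2p}$. Put $Z_i=f_0(\zeta_i)$.

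Since $\cL K$ has finite dimension, there is an integer $d$ such that its elements are determined by the $d$-jets of their $z$-components at $\zeta_0$, and also by those at $\zeta_1$. Let $J_i(s)$ be the $d$-jet of $\Phi_s$ at $Z_i$. It is a formal power series in $s$.

\begin{lemma}\label{param}
For $i=0,1$ there is a real analytic map $\Psi_i$, defined near $(0,Z_i,J_{1-i}(0))$ and independent of $\Phi$, such that
\begin{equation}\label{Psi}
\Phi_s(Z)=\Psi_i\bigl(s,Z,J_{1-i}(s)\bigr)
\end{equation}
as formal power series in $s$ and in the real and imaginary parts of $Z-Z_i$.
\end{lemma}
\begin{proof}
By symmetry we take $i=1$. The maps $(s,z)\mapsto F_s(z,\ov z)$ and $(s,z)\mapsto\widetilde F_s(z,\ov z)$ are real analytic near $(0,z_0)$ with values in $\cL B^p$. By the implicit function theorem, there is a real analytic family of discs $f_{s,Z}$ attached to $M_s$ with
$$
f_{0,Z_1}=f_0,\qquad f_{s,Z}(\zeta_0)=Z_0,\qquad f_{s,Z}(\zeta_1)=Z.
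$$

Choose a real linear map $\pi\colon\cL A^p\to\rr^{\dim\cL K}$ that factors through the $d$-jet at $\zeta_0$ and is bijective on the $z$-components of $\cL K$. The system
\begin{equation}\label{sys}
P\widetilde F_s(z,\ov z)=0,\qquad\pi(z-z_0)=\tau
\end{equation}
has invertible derivative in $z$ at $(s,z)=(0,z_0)$. So it defines a real analytic family of discs $g_{s,\tau}$ attached to $\widetilde M_s$.

The composition $\Phi_s\circ f_{s,Z}$ is a formal power series in $(s,Z-Z_1,\ov Z-\ov Z_1)$, with coefficients in $\cL A^{2p}$ and constant term $f_0$. By \eqref{map}, it is formally attached to $\widetilde M_s$. Thus its $z$-component solves \eqref{sys} with $\tau=\pi(\Phi_s'\circ f_{s,Z}-z_0)$. Formal solutions of \eqref{sys} with constant term $z_0$ are unique. Hence
$$
\Phi_s\circ f_{s,Z}=g_{s,\tau}.
$$
By the chain rule, $\tau$ is a real polynomial in $J_0(s)$ and in the $d$-jet of $f_{s,Z}$ at $\zeta_0$. Evaluation at $\zeta_1$ gives \eqref{Psi}.
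\end{proof}

\subsection{Proof of Theorem~\ref{conv}}
Take the $d$-jets of \eqref{euler} at $Z_0$ and $Z_1$. The right-hand sides involve the $(d+1)$-jets of $\Phi_s$ at these points. Differentiating \eqref{Psi} in $Z$, we express those jets as real analytic functions of $s$ and $J=(J_0,J_1)$. In real coordinates we obtain
\begin{equation}\label{BB}
s\,\frac{dJ}{ds}=G(s,J),
\end{equation}
with $G$ real analytic near $(0,J(0))$.

Formal solutions of such a Briot--Bouquet system converge. We recall the classical argument. Let $A=\partial_JG(0,J(0))$, and fix an integer $k\geq\|A\|+1$, using the maximum norm. Write $J=J^k+s^ku$, where $J^k$ is the Taylor polynomial of degree $k$ and $u(0)=0$. Then \eqref{BB} becomes
$$
(s\partial_s+k-A)u=sH(s,u)
$$
with $H$ convergent. We have $\|(m+k-A)^{-1}\|\leq1$ for all $m\geq0$. So each component of $u$ is majorized by the solution of $U=sH^*(s,U,\dots,U)$, $U(0)=0$, where $H^*$ is a convergent majorant of the components of $H$. This solution converges by the implicit function theorem.

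Thus $J$ converges. By \eqref{Psi}, $|\Phi^{(m)}|\leq C^{m+1}$ on a fixed ball around $Z_1$ for all $m$. Since $\deg\Phi^{(m)}\leq m+2$, the Cauchy estimates at $Z_1$ show that the coefficients of $\Phi^{(m)}$ grow at most exponentially in $m$. Therefore $\Phi$ converges.

Finally, let $\widetilde M=M$, and suppose that $\Phi$ agrees with the identity to order $k+2$. Then $\Phi_s=I+O(s^{k+1})$. Both $J$ and the constant $J(0)$ solve \eqref{BB}. If their difference had a lowest term $cs^m$, then $m>k$ and $(m-A)c=0$, which is impossible. So $J$ is constant, and \eqref{Psi} gives $\Phi=I$. The matrix $A$ involves only $E$ and the choices made at $s=0$. Applying this to $\Phi_2^{-1}\Phi_1$, for two equivalences with the same $(k+2)$-jet, proves the last assertion.\qed

\section{Polynomially convex CR singularities in $\cc^4$}\label{secfour}

We finish with the proof of Theorem~\ref{thres}~(ii). The idea is that a hull which stays close to $M$ on a shell around the origin must coincide with $M$ on that shell.

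We use three known facts. First, compact subsets $K$ of a hyperbolic Bishop quadric are polynomially convex, and polynomials are dense in $C(K)$. This follows from \cite{FS91} by dilation. Second, every neighborhood of a polynomially convex set $K$ contains the hulls of all compact sets lying close enough to $K$. Third, we have Rossi's local maximum principle \cite[\S2.1]{St07}. If $X=\widehat K\setminus K$, $C$ is compact and convex, and $u$ is continuous and plurisubharmonic near $C$, then
\begin{equation}\label{rossi}
\sup_{X\cap C}u\leq\sup\{u(Z)\colon Z\in\ov X\cap C\cap(\partial C\cup K)\}.
\end{equation}

\subsection{Hulls close to a submanifold}
A \emph{cluster point} of a sequence of sets $X_k$ is a limit of points $Z_j\in X_{k_j}$ with $k_j\to\infty$. Consider the following situation.
\begin{itemize}
\item[$(*)$] $M^k$ and $M^0$ are closed smooth $4$-submanifolds of an open set $U\subset\cc^4$, and $M^k\to M^0$ locally in $C^2$. The sets $K_k$ are compact, with $K_k\cap U=M^k$. All cluster points in $U$ of $X_k=\widehat K_k\setminus K_k$ lie in $M^0$.
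\end{itemize}
The first lemma is a variant of a result of L\o w and Wold \cite[Proposition~4]{LW09}.

\begin{lemma}\label{tr}
Under $(*)$, no totally real point of $M^0$ is a cluster point of $X_k$.
\end{lemma}
\begin{proof}
Suppose that $a_k\in X_k$ tend to a totally real point $a$. Let $r_k$ be local defining maps of $M^k$ that converge in $C^2$ to a defining map $r$ of $M^0$. The Levi form of $|r|^2$ is positive definite at $a$. So there are a closed ball $C$ centered at $a$ and $c>0$ such that $u_k=|r_k|^2-c|Z-a_k|^2$ is plurisubharmonic near $C$ for large $k$.

We have $u_k(a_k)>0$, and $u_k\leq0$ on $M^k$. Also $u_k<0$ on $\ov X_k\cap\partial C$ for large $k$, since $r_k\to0$ uniformly there. This contradicts \eqref{rossi}.
\end{proof}

\begin{lemma}\label{hyp}
Assume $(*)$, with $M^k$ and $M^0$ graphs over the $z$-space. Then no hyperbolic point of $M^0$ is a cluster point of $X_k$.
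\end{lemma}
\begin{proof}
Suppose that $a_k\in X_k$ tend to a hyperbolic point $a$. We pass to subsequences freely. By subsection~\ref{graph}, near a small closed ball $B$ centered at $a$ the complex tangents of $M^k$ form a surface $S_k$. These surfaces converge in $C^1$, and they are uniformly transverse to the complex tangent lines.

For $b\in S_k$, let $\Pi_b$ be the orthogonal projection onto the complex tangent line at $b$. It is Lipschitz in $b$, uniformly in $k$. Put
$$
|Z|_b=|\Pi_bZ|+|Z-\Pi_bZ|^{1/2},\qquad d_k(Z)=\min_{b\in S_k\cap B}|Z-b|_b .
$$

\emph{Choice of scale.} Let $B'$ be the concentric ball of half the radius. By Lemma~\ref{tr}, $\eta_k^2:=\max_{\ov X_k\cap B'}d_k$ tends to $0$. Let $Z_k$ maximize $d_k(Z)-\eta_k|Z-a_k|$ on $\ov X_k\cap B'$, and put $s_k=d_k(Z_k)$. Then $0<d_k(a_k)\leq s_k\leq\eta_k^2$ and $|Z_k-a_k|\leq\eta_k$. Moreover,
\begin{equation}\label{pick}
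d_k(Z)\leq2s_k\qquad\text{if $Z\in\ov X_k$ and $|Z-Z_k|\leq s_k/\eta_k$}.
\end{equation}

\emph{Rescaling.} Let $b_k\in S_k$ realize $d_k(Z_k)$. Choose a convergent sequence of affine coordinates $(\zeta,t,\omega)\in\cc\times\cc^2\times\cc$ centered at $b_k$. We require that the complex tangent line be the $\zeta$-axis, that its orthogonal complement be $\{\zeta=0\}$, and that $T_{b_k}M^k=\{\omega=0,\IM t=0\}$. Let $A_k=(\zeta/s_k,t/s_k^2,\omega/s_k^2)$. Then $A_kM^k$ converges locally in $C^2$ to
$$
M^\infty\colon\omega=\varphi(\zeta,\ov\zeta),\qquad\IM t=\psi(\zeta,\ov\zeta).
$$
Here $\varphi$ and $\psi$ are quadratic forms, and $\omega=\varphi$ is a hyperbolic quadric. The manifold $M^\infty$ is totally real outside $S_\infty=\{\zeta=\omega=0,\IM t=0\}$.

We claim that $s_k^{-1}d_k\circ A_k^{-1}$ converges locally uniformly to
$$
d_\infty(Y)=\min_{c\in S_\infty}|Y-c|_a .
$$
Let $A_kY_k\to Y$. Suppose that $b\in S_k$ satisfies $|Y_k-b|_b=O(s_k)$. Then $|b-b_k|=O(s_k)$. Transversality and the Lipschitz bound give
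$$
|b-b_k|\leq C|(I-\Pi_{b_k})(b-b_k)|\leq O(s_k^2)+O(s_k)|b-b_k|.
$$
So $|b-b_k|=O(s_k^2)$. The limits of $A_kb$, for $b\in S_k$ with $|b-b_k|=O(s_k^2)$, are exactly the points $c\in S_\infty$, because $S_k$ is a graph over $\RE t$. For such $b$ we have $(\Pi_b-\Pi_{b_k})(Y_k-b)=O(s_k^3)$. Hence $s_k^{-1}|Y_k-b|_b\to|Y-c|_a$, and the claim follows.

By \eqref{pick}, all cluster points of $A_kX_k$ lie in $T=\{d_\infty\leq2\}$. On $T$ the coordinates $\zeta,\omega,\IM t$ are bounded. The bounded sequence $A_kZ_k$ provides a cluster point with $d_\infty=1$.

\emph{The cluster points lie in $M^\infty$.} Let $Y\in T\setminus M^\infty$. There is a continuous plurisubharmonic function $u(\zeta,\omega,\IM t)$ with $u(Y)>0$ and $\sup_{M^\infty\cap T}u<0$. If $\omega\neq\varphi$ at $Y$, this follows from the polynomial convexity of the hyperbolic quadric. Otherwise $c=|\IM t_j-\psi_j|(Y)>0$ for some $j$. We then take $u=\pm(\IM t_j-\RE g)-c/2$, where the polynomial $g(\zeta,\omega)$ approximates $\psi_j$ within $c/3$ on a large compact piece of the quadric.

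Let $u'=u-\eta\RE\sum_j(t_j-t_j(Y))^2$. For small $\eta>0$, it is positive at $Y$ and negative on $M^\infty\cap T$. For large $R$ it is also negative on $T\cap\{|\RE t|=R\}$. Apply \eqref{rossi} to $A_kK_k$ and $u'$, with $C$ the product of $\{|\RE t|\leq R\}$ and a large ball in $(\zeta,\omega,\IM t)$. We get $u'<0$ on $A_kX_k\cap C$ for large $k$. So $Y$ is not a cluster point.

Now $(*)$ holds for $A_kK_k$ in every ball. By Lemma~\ref{tr}, all cluster points lie in $S_\infty$. This contradicts the existence of one with $d_\infty=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thres} (ii)}
Let $Q_{E_0}$ be a product of two hyperbolic quadrics. Its complex tangents other than the origin are one-dimensional and hyperbolic. Put
$$
D_j=\{|z|\leq2^{-j},\ |w|\leq4^{-j}\},\qquad\Sigma_j=D_{j+1}\setminus\operatorname{int}D_{j+2}.
$$
The set $Q_{E_0}\cap D_0$ is polynomially convex.

There is $\eta>0$ such that, if $\|F-E_0\|_{C^2(|z|\leq2)}<\eta$ and $K$ is the part of the graph of $F$ in $D_0$, then $\widehat K\cap\Sigma_0\subset K$. Otherwise a sequence of counterexamples would satisfy $(*)$ in $\operatorname{int}D_0$ and have a cluster point in $\Sigma_0$. This is excluded by Lemmas \ref{tr} and~\ref{hyp}.

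Let $E$ be within $\eta/2$ of $E_0$, and let $M$ have quadratic part $E$. After a dilation, $F_s$ is within $\eta$ of $E_0$ for all $0<s\leq1$. With $K_j=M\cap D_j$ we obtain
$$
\widehat K_j\cap\Sigma_j\subset M,\qquad j\geq0.
$$
Since $\partial D_{j+1}\subset\Sigma_j$, \eqref{rossi} gives $\widehat K_j\cap D_{j+1}\subset\widehat K_{j+1}$.

A non-zero point of $\widehat K_1$ lies in some $\Sigma_j$. By the last inclusion it lies in $\widehat K_j$, and hence in $M$. Therefore $K_1$ is polynomially convex.\qed

\end{document}
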